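\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oW}{\overline{W}}
\newcommand{\uW}{\underline{W}}
\newcommand{\ow}{\overline{w}}
\newcommand{\uw}{\underline{w}}

\title{Percolation games without orientation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Garnier and Ziliotto proved that oriented i.i.d.\ percolation games have a limit value, and asked whether orientation can be removed. We prove that the limit value exists for every controllable game on $\Z^d$, $d\ge2$, and for their benchmark game on $\Z^2$, under any bounded stationary payoff law with a finite range of dependence. An example shows that some assumption on the transitions is necessary in this class. The same proof shows that coercive first-order Hamilton-Jacobi equations homogenize in finite-range environments, with no convexity assumption.
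\end{abstract}

\section{Introduction}

In a zero-sum stochastic game with finitely many states and actions \cite{Sh}, the value $v_n$ of the $n$-stage game converges as $n\to\infty$ \cite{BK}. Few general results of this kind are available for infinite state spaces. Garnier and Ziliotto \cite{GZ} introduced \emph{percolation games}, where two players move a token on $\Z^d$ and collect random payoffs that are revealed before play starts. Their main theorem states that $v_n$ converges almost surely to a constant when the payoffs are i.i.d.\ and the game is \emph{oriented}, that is, when every move advances in a fixed direction. They asked what happens without orientation, with or without controllability. As a benchmark they proposed the planar game in which each player commands one coordinate.

Attia, Lichev, Mitsche, Saona and Ziliotto \cite{ALMSZ} extended the theorem to a class of acyclic directed graphs. Gonz\'alez Garc\'ia and Vigeral \cite{GV} removed orientation when there is one player and the payoffs are i.i.d.\ across both states and actions. Sep\'ulveda and Ziliotto \cite{SZ} studied the benchmark with Bernoulli costs on edges, and showed that the infinite game with limsup average cost has a deterministic value. Convergence of $v_n$ in that game is reported as open in \cite{GV}. The difficulty is that the token can return to the same place many times. A few payoffs may then have a macroscopic influence, and the martingale argument of \cite{GZ} breaks down.

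The same difficulty arises in the stochastic homogenization of non-convex Hamilton-Jacobi equations, which motivated the model. Homogenization can fail in stationary ergodic environments \cite{Z,FS}. Under a finite range of dependence, it has been proved for Hamiltonians that are positively homogeneous \cite{AC}, have strictly star-shaped sublevel sets \cite{FS}, or come from oriented dynamics \cite{DSZ}.

This paper proves the existence of the limit value for controllable games in dimension $d\geq 2$ and for the benchmark, and deduces homogenization for general coercive Hamiltonians. It also gives a finite-range game with no limit value. We do not settle the case of i.i.d.\ payoffs with completely arbitrary transitions.

The method is to add a terminal payoff $p\cdot z$ and to study the upper and lower limits of the value as functions of $p$. Where the upper limit has a nonzero gradient, Player 2 can force the token to travel almost in a straight line. The token then keeps meeting fresh payoffs, and this gives convergence in probability. It remains to treat the regions where one of the two limits is flat, which we do by an argument based on convex sets of slopes.

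\section{Model and results}

A \emph{percolation game} consists of finite action sets $I$ and $J$, a transition function $q:I\times J\to\Z^d$, and uniformly bounded random payoffs $g(z,i,j)$ whose joint law is invariant under translations of $z\in\Z^d$. Both players know $g$. At stage $m$, in state $z_m$, Player 1 chooses $i_m$, and Player 2 sees it and chooses $j_m$. Player 2 pays $g(z_m,i_m,j_m)$ to Player 1, and $z_{m+1}=z_m+q(i_m,j_m)$. We write $v_n(z)$ for the value of the game that starts from $z$ and whose payoff is the average over $n$ stages.

\begin{definition}
The game has \emph{finite range} if there is $\rho$ such that the payoffs attached to any two sets of states at distance greater than $\rho$ are independent.
\end{definition}

The i.i.d.\ games of \cite{GZ} have finite range, and so do games with i.i.d.\ payoffs on edges.

\begin{definition}
The game is \emph{oriented} if there is $u\in\Z^d$ with $q(i,j)\cdot u>0$ for all $(i,j)$. It is \emph{controllable} if there is an integer $L$ such that one given player can force the state, from $0$, to visit any prescribed nearest neighbor of $0$ within $L$ stages. It is a \emph{crossing game} if $d=2$, $I=J=\{-1,1\}$ and $q(i,j)=(i,j)$.
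\end{definition}

The benchmark of \cite{GZ} and the game of \cite{SZ} are crossing games.

\begin{theorem}\label{thm:main}
Consider a percolation game with finite range. Assume that it is oriented, or that it is controllable and $d\ge2$, or that it is a crossing game. Then there is a constant $v_\infty$ such that, for all $z\in\Z^d$, $\eps>0$ and $k\ge1$,
\[
\P\big(|v_n(z)-v_\infty|\ge\eps\big)=O(n^{-k}).
\]
In particular, $v_n(z)$ converges almost surely to $v_\infty$.
\end{theorem}

By a union bound, $\sup_{|z|\le n^3}|v_n(z)-v_\infty|\to0$ almost surely. As in \cite{GV}, each player can therefore guarantee $v_\infty$ up to $o(1)$ in all long games, by playing optimally in consecutive blocks of lengths $1,2,3,\dots$ In particular, the value studied in \cite{SZ} is the limit of the $n$-stage values.

The rate of convergence in \cite[Theorem 2.3]{GZ} has no analogue for controllable games. Indeed, let Player 1 move alone and be allowed to stand still, with i.i.d.\ payoffs $g(z)$. Then $v_\infty=\operatorname{ess\,sup}g$, whereas $v_n(0)$ is at most the largest payoff within reach. For a thin upper tail, that maximum converges arbitrarily slowly.

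\begin{theorem}\label{thm:ce}
There is a percolation game on $\Z^2$, with finite range and payoffs in $\{0,1\}$, such that almost surely, for all $z$,
\[
\liminf_{n\to\infty}v_n(z)=\tfrac12\qquad\text{and}\qquad\limsup_{n\to\infty}v_n(z)=1.
\]
\end{theorem}

\section{Proofs}

Throughout, $B_r$ is the closed Euclidean ball of radius $r$ centered at $0$, and $\ell_p(z):=p\cdot z$. Functions on $\R^d$ are restricted to $\Z^d$ when necessary. A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the $n$-th event fails with probability $O(n^{-k})$ for every $k$.

\subsection{A criterion for convergence}

Call \emph{local operator} a random map $\Psi$, acting on Lipschitz functions $\Z^d\to\R$, with the following properties for some constants $Q\ge1$, $G$ and $\rho$.
\begin{itemize}
\item If $a\in\R$ and $f\le f'+a$ on $z+B_Q$, then $\Psi f(z)\le\Psi f'(z)+a$. Moreover, $|\Psi0|\le G$.
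\item The random maps $\Psi_z:f\mapsto\Psi[f(\cdot-z)](z)$, $z\in\Z^d$, form a stationary family with range of dependence $\rho$.
\end{itemize}
The Shapley operator of a finite-range game,
\[
\Psi f(z):=\max_{i\in I}\min_{j\in J}\{g(z,i,j)+f(z+q(i,j))\},
\]
is a local operator, and $nv_n=\Psi^n0$.

For any local operator, $\Psi^n$ satisfies the above comparison property with radius $Qn$, and $\Psi^nf(z)$ depends only on the $\Psi_y$ with $y\in z+B_{Qn}$. If $f$ is $L$-Lipschitz, then
\begin{equation}\label{eq:time}
|\Psi^{n+1}f-\Psi^nf|\le G+QL\qquad(n\ge0).
\end{equation}
Set $v_n^p:=(\Psi^n\ell_p-\ell_p)/n$ and $v_n:=v_n^0$. The field $v_n^p(z)$ is stationary in $z$ and $Q$-Lipschitz in $p$. Define
\begin{align*}
\oW(p)&:=\inf\{c: v_n^p(0)\le c\ \text{w.o.p.}\},&\ow(p)&:=\inf\{c:\P(v_n^p(0)\le c)\to1\},\\
\uW(p)&:=\sup\{c: v_n^p(0)\ge c\ \text{w.o.p.}\},&\uw(p)&:=\sup\{c:\P(v_n^p(0)\ge c)\to1\}.
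\end{align*}
These functions are deterministic and $Q$-Lipschitz, and $\uW\le\uw\le\ow\le\oW$. We consider two conditions.
\begin{enumerate}[(R1)]
\item For every positively homogeneous Lipschitz function $f$ and every $\eps>0$, there is $\eta>0$ such that, w.o.p., $|\Psi^nf(z)-\Psi^nf(0)|\le\eps n$ for all $z\in B_{\eta n}$.
\item For all $c_1<c_2$, the set $\{p:\uW(p)\le c_1,\ \oW(p)\ge c_2\}$ is bounded.
\end{enumerate}

\begin{theorem}\label{thm:crit}
If $d\ge2$ and a local operator satisfies \emph{(R1)} and \emph{(R2)}, then $\uW=\oW$.
\end{theorem}

The operator $f\mapsto-\Psi(-f)$ is also local, and it inherits (R1) and (R2). Passing to it exchanges the roles of the two players. We refer to this as symmetry.

\begin{lemma}\label{lem:basic}
Let $P\subset\R^d$ be compact, and let $\eps,k,\Lambda>0$.
\begin{enumerate}[(i)]
\item W.o.p., $v_n^p(z)\le\oW(p)+\eps$ for all $p\in P$ and $z\in B_{n^k}$.
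\item Under \emph{(R1)}, with probability tending to $1$, $v_n^p(z)\ge\uw(p)-\eps$ for all $p\in P$ and $z\in B_{\Lambda n}$.
\item If $\phi:\R^d\to\R$ is Lipschitz and $\nabla\phi$ is $\Lambda$-Lipschitz, then
\[
\Psi^n\phi(z)\le\phi(z)+n\,v_n^{\nabla\phi(z)}(z)+\Lambda Q^2n^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii), it suffices to consider a finite net of $P$. Then (i) is a union bound. For (ii), cover $B_{\Lambda n}$ by a bounded number of balls of radius $\eta n$ centered at lattice points, and use (R1) in each. For (iii), compare $\phi$ with its tangent plane on $z+B_{Qn}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

The proof rests on three propositions. The first one holds in every dimension.

\begin{proposition}\label{prop:flat}
Assume \emph{(R1)}. Then $\oW$ is locally constant on the open set $\{\uw<\oW\}$, and $\uW$ is locally constant on the open set $\{\uW<\ow\}$.
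\end{proposition}

\begin{proof}
By symmetry, we prove only the first assertion. A Lipschitz function whose gradient vanishes almost everywhere on an open set is locally constant there. So it suffices to show that $\uw(p_0)=\oW(p_0)$ whenever $\oW$ is differentiable at $p_0$ with gradient $\xi\ne0$. Replacing $\Psi$ by $f\mapsto\Psi(f+\ell_{p_0})-\ell_{p_0}-\oW(p_0)$, we may assume that $p_0=0$ and $\oW(0)=0$. Note that $|\xi|\le Q$.

Suppose that $\uw(0)<0$. By (R1), there are $\eps,\beta,\eta\in(0,1)$ and an infinite set $\mathcal M$ of integers such that, for $m\in\mathcal M$ and $y\in\R^d$, the event
\[
A_m(y):=\{v_m\le-\eps\text{ on }y+B_{\eta m}\}
\]
has probability at least $\beta$. We will deduce that $\oW(0)<0$, which is a contradiction.

\medskip\noindent\textbf{Step 1.} \emph{There is $\gamma>0$ such that $\P(v_{m^2}(0)\ge-\gamma)$ decays faster than any power of $m$ along $\mathcal M$.}

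Let $\kappa>0$ be small, depending only on $\beta,\eta,\xi,Q,d$. Choose $\delta\in(0,\eps/(4Q)]$ such that $\oW(p)\le\xi\cdot p+\kappa\delta$ on $B_\delta$, and put $\gamma:=\kappa\delta$. For $x\in\Z^d$, define
\[
f_x(y):=\delta|y-x-m\xi|,\qquad X(x):=\Psi^mf_x(x)/m.
\]
Since $f_x\le\eps m/2$ on $x+B_{Qm}$, we have
\begin{equation}\label{eq:X1}
X(x)\le v_m(x)+\eps/2.
\end{equation}
We claim that
\begin{equation}\label{eq:X2}
\text{w.o.p.,}\qquad X\le4\kappa\delta\quad\text{on }B_{Qm^2}.
\end{equation}
Let $s:=\lfloor\sqrt m\rfloor$ and $\phi_a(y):=\delta(\kappa^2m^2+|y-a|^2)^{1/2}$. This function is convex, and its gradient takes values in $B_\delta$ and is $\delta/(\kappa m)$-Lipschitz. By Lemma \ref{lem:basic}(i) and (iii), w.o.p.\ we have, for all $a\in\R^d$,
\[
\Psi^s\phi_a\le\phi_a+s\,\xi\cdot\nabla\phi_a+2\kappa\delta s\le\phi_{a-s\xi}+2\kappa\delta s\qquad\text{on }B_{Qm}.
\]
Iterate this $\lfloor m/s\rfloor$ times, starting from $\phi_{m\xi}\ge f_0$, and use \eqref{eq:time} for the remaining stages. We get $\Psi^mf_0(0)\le3\kappa\delta m+O(s)$. Stationarity and a union bound give \eqref{eq:X2}.

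Set $u_k:=\Psi^{(m-k)m}0$ for $0\le k\le m$. Let $x_0:=0$, and let $x_{k+1}$ maximize $u_{k+1}-f_{x_k}$ on $x_k+B_{Qm}$. By comparison,
\[
u_k(x_k)\le mX(x_k)+u_{k+1}(x_{k+1})-f_{x_k}(x_{k+1}).
\]
Write $x_k':=x_k-km\xi$. Summing over $k$ yields
\[
m^2v_{m^2}(0)\le m\sum_{k<m}X(x_k)-\delta\sum_{k<m}|x_{k+1}'-x_k'|.
\]
Assume that the event in \eqref{eq:X2} holds and that $v_{m^2}(0)\ge-\gamma$. Then \eqref{eq:X1} and $\delta\le\eps/4$ give
\begin{equation}\label{eq:straight}
\sum_{k<m}|x'_{k+1}-x'_k|\le5\kappa m^2,\qquad\#\{k<m:v_m(x_k)\le-\eps\}\le3\kappa m.
\end{equation}
Thus there is an almost straight path that almost always avoids the places favorable to Player 2. A Peierls-type count will show that this is very unlikely.

Consider the grid $\frac{\eta m}{2\sqrt d}\Z^d$; every point of $\R^d$ is within $\eta m/4$ of it. Let $y_0:=0$. Keep $y_k:=y_{k-1}$ if $|x'_k-y_{k-1}|\le\eta m$, and otherwise let $y_k$ be a grid point nearest to $x'_k$. Between two updates, $x'$ moves by at least $3\eta m/4$, so $y$ moves by at most twice as much as $x'$. Hence the points $c_k:=y_k+km\xi$ satisfy $|c_k-x_k|\le\eta m$, and
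\begin{equation}\label{eq:adm}
\sum_{k<m}|y_{k+1}-y_k|\le10\kappa m^2,\qquad|c_{k+1}-c_k|\le3Qm.
\end{equation}
By \eqref{eq:straight}, at most $3\kappa m$ of the events $A_m(c_k)$, $k<m$, occur.

Now fix a deterministic grid sequence $(y_k)$ with $y_0=0$ that satisfies \eqref{eq:adm}. If $20\kappa\le|\xi|$, the projection of $c_k$ on the direction of $\xi$ advances in total by at least $|\xi|m^2/2$. Select the first indices at which it reaches the successive multiples of $8Qm$. For large $m$, this gives at least $\alpha m$ indices $k<m$, with $\alpha:=|\xi|/(17Q)$, whose points $c_k$ are at mutual distance at least $5Qm$. The corresponding events $A_m(c_k)$ are independent. If $6\kappa\le\alpha\beta$, Hoeffding's inequality shows that the probability that at most $3\kappa m$ of them occur is at most $e^{-\alpha\beta^2m/2}$.

For any $\lambda>0$, the number of such sequences is at most
\[
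e^{20\lambda\sqrt d\,\kappa m/\eta}\Big(\sum_{\zeta\in\Z^d}e^{-\lambda|\zeta|}\Big)^m.
\]
Taking $\lambda$ large and then $\kappa$ small makes this at most $e^{\alpha\beta^2m/4}$. A union bound completes Step 1.

\medskip\noindent\textbf{Step 2.} \emph{The estimate propagates to all larger scales.}

Let $e:=-\xi/|\xi|$. Choose $t_1\in(0,\gamma/(2Q)]$ with $\oW(t_1e)<0$, and then $c_*<0$ with $c_*>\max\{-\gamma/2,\oW(t_1e)\}$. Define
\[
\pi_n(c):=\P\Big(\max_{0\le t\le t_1}v_n^{te}(0)>c\Big).
\]
By Step 1, $\pi_n(c_*)\le n^{-4d-1}$ for arbitrarily large $n$. We claim that there are a constant $C$ and a sequence $(\eps_n)$, decaying faster than any power of $n$, such that for large $n$ and all $c\in[c_*,0]$,
\begin{equation}\label{eq:up}
\pi_n(c)\le n^{-4d-1}\quad\Longrightarrow\quad\pi_N(c+Cn^{-1/4})\le\eps_n\quad\text{for all }N\in[n^2,n^4].
\end{equation}
Call $z\in B_{Qn^4}$ \emph{bad} if $\max_{t\le t_1}v_n^{te}(z)>c$. The expected number of bad points is at most $1/2$. So the probability that there are $\lceil\sqrt n\rceil$ bad points at mutual distance greater than $3Qn$ is at most $2^{-\sqrt n}$. Outside this event, $\{e\cdot z:z\text{ bad}\}$ is covered by a union $E$ of at most $\lceil\sqrt n\rceil$ intervals of length $6Qn$. Also, w.o.p., $v_n^{t_1e}\le c_*$ on $B_{Qn^4}$. Assume that both properties hold.

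For $t\in[0,t_1]$, put
\[
\chi(r):=\big(1-n^{-5/4}\operatorname{dist}(r,E)\big)^+,\qquad\phi(z):=\int_0^{e\cdot z}\big(t+(t_1-t)\chi(r)\big)\,dr.
\]
Then $|\phi-\ell_{te}|=O(n^{7/4})$. The gradient of $\phi$ is $O(n^{-5/4})$-Lipschitz, takes values in the segment $[0,t_1e]$, and equals $t_1e$ at every bad point. Lemma \ref{lem:basic}(iii) gives $\Psi^n\phi\le\phi+cn+O(n^{3/4})$ on $B_{Qn^4}$. Iterating, and using \eqref{eq:time} for the last stages, we obtain
\[
Nv_N^{te}(0)\le\big(c+O(n^{-1/4})\big)N+O(n^{7/4})
\]
uniformly in $t$. This proves \eqref{eq:up}.

Start from a large $n$ with $\pi_n(c_*)\le n^{-4d-1}$, and apply \eqref{eq:up} at the scales $n,n^2,n^4,\dots$ The total loss $C\sum_{j\ge0}n^{-2^j/4}$ is less than $|c_*|/2$, and the intervals in \eqref{eq:up} cover all $N\ge n^2$. Hence $v_N(0)\le c_*/2$ w.o.p., so that $\oW(0)<0$.
\end{proof}

For a compact convex set $K\subset\R^d$, let $\sigma_K:=\max_{p\in K}\ell_p$ and
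\[
\uW(K):=\sup\{c:\Psi^n\sigma_K(0)\ge cn\ \text{w.o.p.}\}.
\]
This quantity is nondecreasing in $K$ and $Q$-Lipschitz for the Hausdorff distance, and $\uW(\{p\})=\uW(p)$.

Suppose that Player 2 does much better on a rare event than she typically does. The next proposition says that she then does as well, on a rare event, against a convex terminal payoff. Such a payoff penalizes her for letting the token escape.

\begin{proposition}\label{prop:cone}
Assume \emph{(R1)} and \emph{(R2)}, and let $\uW(p_0)<c<\uw(p_0)$. There is a compact convex set $K$, with $p_0$ in its interior, such that $\uW(K)=\uW(p_0)$ and $\uw\le c$ on $\partial K$.
\end{proposition}

\begin{proof}
Let $a:=\uW(p_0)$, $\delta:=(c-a)/(8Q)$ and $D:=\{\uw\ge c\}$. Define compact convex sets by
\[
K_0:=\{p_0\},\qquad K_{j+1}:=\operatorname{conv}\Big(K_j\cup\big((K_j\cap D)+B_\delta\big)\Big).
\]
We will show that $\uW(K_j)\le a$ for all $j$.

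This implies the proposition. Indeed, each $K_j\cap D$ then lies in $\{\uW\le a,\ \oW\ge c\}$, so the $K_j$ are uniformly bounded by (R2). They increase to a compact convex set $K:=\overline{\bigcup_jK_j}$, and $\uW(K)=a$. If $p\in K$ and $\uw(p)>c$, take $p_j\in K_j$ converging to $p$. For large $j$ we have $p_j\in D$, hence $p_j+B_\delta\subset K$. So $p$ is an interior point of $K$.

Fix $j\ge1$, an integer $\Lambda\ge1$, and numbers $a<b'<b\le(a+c)/2$. Note that $c-b\ge4\delta Q$.

\medskip\noindent\textbf{Step 1.} \emph{Every point is surrounded by a typical annulus.}

Let $E(x,m)$ be the event that
\[
v_m^p(x+y)\ge c-\delta Q\qquad\text{for all }p\in K_j\cap D\text{ and }2Qm<|y|\le2^j\Lambda Qm.
\]
By Lemma \ref{lem:basic}(ii), its probability tends to $1$ as $m\to\infty$. It depends only on the $\Psi_{x+y}$ with $Qm<|y|\le(2^j\Lambda+1)Qm$.

Let $\Theta:=2^{j+1}\Lambda+2$, and consider the scales $m=\lceil\sqrt N\rceil\Theta^i$ for $0\le i\le\ln N/(4\ln\Theta)$. For large $N$ and fixed $x$, the corresponding events are independent. They all fail with probability at most $o(1)^{\ln N/(4\ln\Theta)}$, which decays faster than any power of $N$. Hence, w.o.p., for every $x\in B_{QN}$ there is an integer $m\in[\sqrt N,2N^{3/4}]$ such that $E(x,m)$ holds.

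By definition of $a$, there are $k$ and infinitely many $N$ for which, with probability at least $N^{-k}$, this property holds together with $v_N^{p_0}(0)\le b'$. We work on that event.

\medskip\noindent\textbf{Step 2.} \emph{A point favorable to Player 2 at all scales.}

Let $(t_0,x)$ minimize $\Psi^t\ell_{p_0}(y)-\ell_{p_0}(y)-bt$ over $0\le t\le N$ and $|y|\le Q(N-t)$. The minimum is at most $-(b-b')N$, so \eqref{eq:time} shows that $t_0$ is at least a fixed positive fraction of $N$. For $0\le s\le t_0$, set
\[
U_s(y):=\Psi^{t_0-s}\ell_{p_0}(x+y)-\Psi^{t_0}\ell_{p_0}(x)+bs.
\]
Let $\widetilde\Psi$ be the operator seen from $x$, so that $\widetilde\Psi_y=\Psi_{x+y}$. Then $U_0(0)=0$ and $U_s=\widetilde\Psi^rU_{s+r}-br$ whenever $s+r\le t_0$. By minimality, $U_s\ge\ell_{p_0}$ on $B_{Qs}$.

\medskip\noindent\textbf{Step 3.} \emph{Enlarging the set of slopes.}

Take $m$ as in Step 1 for the point $x$, and put $R_i:=2^{j-i}\Lambda m$. For large $N$ we have $R_0\le t_0$. We show by induction on $i\le j$ that
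\begin{equation}\label{eq:ind}
U_s\ge\sigma_{K_i}-2i\delta Qm\quad\text{on }B_{Qs},\qquad\text{for }0\le s\le R_i.
\end{equation}
The case $i=0$ is Step 2. Assume \eqref{eq:ind} for some $i<j$. Fix $p\in K_i\cap D$ and $e\in B_\delta$, and let $\theta_s:=\min\{1,2-2s/R_i\}$. We prove, by downward induction on $s\le R_i$, that
\begin{equation}\label{eq:barrier}
U_s(y)\ge(p+\theta_se)\cdot y-2(i+1)\delta Qm\qquad\text{for }|y|\le Qs.
\end{equation}
If $s>R_i-m$ or $|y|\le2Qm$, then $|\theta_s\,e\cdot y|\le2\delta Qm$, and \eqref{eq:barrier} follows from \eqref{eq:ind}. Otherwise, write $p':=p+\theta_se$. Since $|\theta_s-\theta_{s+m}|\le2m/R_i$, inequality \eqref{eq:barrier} at time $s+m$ gives
\[
U_{s+m}\ge\ell_{p'}-2(i+2)\delta Qm\qquad\text{on }y+B_{Qm}.
\]
On $E(x,m)$ we have $v_m^{p'}(x+y)\ge c-2\delta Q\ge b+2\delta Q$. Therefore
\[
U_s(y)\ge p'\cdot y+m\big(v_m^{p'}(x+y)-b\big)-2(i+2)\delta Qm\ge p'\cdot y-2(i+1)\delta Qm,
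\]
which is \eqref{eq:barrier}. For $s\le R_{i+1}$ we have $\theta_s=1$. Taking the supremum over $p$ and $e$, and combining with \eqref{eq:ind}, we obtain \eqref{eq:ind} for $i+1$.

\medskip
Finally, use \eqref{eq:ind} with $i=j$ and $s=n:=\Lambda m$. Since $0=\widetilde\Psi^nU_n(0)-bn$, we get
\[
\widetilde\Psi^n\sigma_{K_j}(0)\le(b+2j\delta Q/\Lambda)\,n.
\]
There are $O(N^{d+1})$ possible pairs $(x,n)$, and $n\ge\sqrt N$. By stationarity, for some deterministic $n\ge\sqrt N$, the same inequality holds for $\Psi$ with probability at least $N^{-k-d-2}\ge n^{-2(k+d+2)}$. Hence $\uW(K_j)\le b+2j\delta Q/\Lambda$. Let $\Lambda\to\infty$ and $b\downarrow a$.
\end{proof}

The third proposition turns a rare event of this kind into a trap. If Player 2 can reliably bring the token back to the place where the event occurs, then she can exploit it again and again.

\begin{proposition}\label{prop:trap}
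Assume \emph{(R1)}. For every compact convex set $K$ and every $p\in K$,
\[
\uw(p)\le\max\Big\{\uW(K),\ \max_{\partial K}\oW\Big\}.
\]
\end{proposition}

\begin{proof}
Let $b$ exceed the right-hand side, and let $\eps>0$. Write $\sigma:=\sigma_K$ and $L:=\max_{p'\in K}|p'|$. By (R1) and the definition of $\uW(K)$, there are $\eta\in(0,1)$, an integer $k$ and infinitely many $n$ such that the event
\[
A_n:=\{\Psi^n\sigma\le\sigma+(b+2\eps)n\ \text{ on }B_{\eta n}\}
\]
has probability at least $n^{-k}$. We restrict attention to these $n$.

Fix $\eta'>0$ with $2QL\eta'\le\eps\eta$. Let $\phi$ be the mollification of $\sigma$ at radius $\eta'n$. Then $|\phi-\sigma|\le L\eta'n\le\eps n/2$, and $\nabla\phi$ is $O(1/n)$-Lipschitz with values in $K$. For almost every $y'$ within $\eta'n$ of $y$,
\[
\nabla\sigma(y')\cdot y=\sigma(y')+\nabla\sigma(y')\cdot(y-y')\ge\sigma(y)-2L\eta'n.
\]
Averaging, $\nabla\phi(y)\cdot y\ge\sigma(y)-2L\eta'n$. So if $|y|>\eta n$, then $\nabla\phi(y)$ is within $2L\eta'/\eta$ of $\partial K$, and $\oW(\nabla\phi(y))\le b+\eps$.

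Let $N:=n^{k+3}$, $m:=\lfloor\sqrt n\rfloor$ and $\phi_x:=\phi(\cdot-x)$. Take $n^{k+1}$ lattice points on a coordinate axis, starting at $0$ and with spacing $\lceil5Qn\rceil$. The translates of $A_n$ to these points are independent. With probability at least $1-e^{-n}$, one of them occurs, at a point $x$ with $|x|=O(n^{k+2})$. Then
\[
\Psi^n\phi_x(z)\le\phi_x(z)+(b+3\eps)n\qquad\text{if }|z-x|\le\eta n.
\]
Moreover, by Lemma \ref{lem:basic}(i) and (iii), w.o.p.,
\[
\Psi^m\phi_x(z)\le\phi_x(z)+(b+3\eps)m\qquad\text{if }|z-x|>\eta n\text{ and }z\in B_{QN}.
\]
These two inequalities imply that, for a constant $C$ and all $t\le N$,
\[
\Psi^t\phi_x\le\phi_x+(b+3\eps)t+Cn\qquad\text{on }B_{Q(N-t)}.
\]
Indeed, for $t\le n$ this follows from \eqref{eq:time}. For $t>n$, write $\Psi^t=\Psi^\tau\Psi^{t-\tau}$, with $\tau=n$ or $\tau=m$ according to the position of $z$, and use induction on $t$.

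Since $\ell_p\le\phi_x+o(N)$ and $\phi_x(0)=o(N)$, we conclude that $v_N^p(0)\le b+4\eps$ with probability tending to $1$ along a subsequence. Hence $\uw(p)\le b+4\eps$.
\end{proof}

We can now prove Theorem \ref{thm:crit}. Suppose that $\uW\ne\oW$. For some $c_1<c_2$, the set
\[
Z:=\{\uW\le c_1,\ \oW\ge c_2\}
\]
is nonempty. It is compact by (R2). Let $p_0$ be a point of $Z$ of maximal norm. The functions $\oW$ and $\uW$ cannot both be constant near $p_0$. By symmetry, assume that $\oW$ is not. Proposition \ref{prop:flat} then gives
\begin{equation}\label{eq:last}
\uw(p_0)=\oW(p_0)\ge c_2.
\end{equation}
Fix $c\in(c_1,c_2)$, and let $K$ be given by Proposition \ref{prop:cone}. Then $\uW\le\uW(K)\le c_1$ on $K$.

Consider the closed set $Y:=\{p\in\partial K:\oW(p)\ge c_2\}$. At each of its points $\uw\le c<\oW$, so $Y$ is relatively open in $\partial K$ by Proposition \ref{prop:flat}. A point of $K$ of maximal norm belongs to $\partial K$ and has norm greater than $|p_0|$. It lies outside $Z$, and hence outside $Y$. Since $d\ge2$ and $K$ has nonempty interior, $\partial K$ is connected. Therefore $Y$ is empty.

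Proposition \ref{prop:trap} now gives $\uw(p_0)<c_2$, which contradicts \eqref{eq:last}.\qed

\subsection{Proof of Theorem \ref{thm:main}}

Let $\Psi$ be the Shapley operator, and let $G$ bound the payoffs. It suffices to show that $\uW(0)=\oW(0)$. Almost sure convergence then follows from the Borel-Cantelli lemma. Below, $f$ is a Lipschitz function, and $C$ denotes constants that depend only on the game and on the Lipschitz constant of $f$.

\paragraph{Oriented games.}
We obtain (R1) from the martingale argument of \cite{GZ}. Let $\mathcal F_r$ be generated by the payoffs on $\{z\cdot u\le r\}$. Any play spends a bounded number of stages in the slab $\{r<z\cdot u\le r+1+\rho|u|\}$. Setting the payoffs to $0$ there changes $\Psi^nf(z)$ by at most $C$, and the modified variable has the same conditional expectation given $\mathcal F_r$ and given $\mathcal F_{r+1}$. By Azuma's inequality and a union bound, w.o.p.\ $\Psi^nf(z)$ is within $\eps n$ of its mean for all $z\in B_n$. By stationarity, this mean is $C$-Lipschitz in $z$. This proves (R1).

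Since $v_n^{p+tu}\ge v_n^p+t$ for $t>0$, neither $\oW$ nor $\uW$ is constant on any ball. Proposition \ref{prop:flat} gives $\oW=\uw\le\ow=\uW$.

\paragraph{Controllable games.}
Say that Player 1 is the controlling player; the other case is symmetric. If $z$ and $z'$ are neighbors and $n\ge L$, he can steer the token from $z$ to $z'$ and then play optimally. With \eqref{eq:time}, this gives $\Psi^nf(z)\ge\Psi^nf(z')-C$, and (R1) follows.

He can also move along any coordinate direction at speed at least $1/L$. Hence $\uW(p)\ge\max_k|p_k|/L-G$, and (R2) follows. Theorem \ref{thm:crit} applies.

\paragraph{Crossing games.}
Play from $0$ stays in the lattice of points with even coordinate sum, which is isomorphic to $\Z^2$. We verify (R1) and (R2) on that lattice. Let $\mu_{ij}:=\mathbb E\,g(0,i,j)$.

\begin{lemma}\label{lem:lln}
For every $\eps>0$ there is $\eta_0>0$ such that the following holds w.o.p., for each pair $(i,j)$. Consider any play of length $k\le n$ starting in $B_n$, in which one player always plays as in $(i,j)$ and the other deviates from $(i,j)$ at most $\eta_0n$ times. Then its total payoff is within $\eps n$ of $k\mu_{ij}$.
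\end{lemma}

\begin{proof}
Along a fixed play of this kind, one coordinate is strictly monotone. The stages thus split into $\lfloor\rho\rfloor+1$ classes, each of which has independent payoffs. The expected total is within $2G\eta_0n$ of $k\mu_{ij}$. By Hoeffding's inequality, the probability of a deviation of $\eps n/2$ from this expectation is exponentially small in $n$, at a rate that does not depend on $\eta_0$. The number of plays is at most $n^{O(1)}e^{hn}$, where $h\to0$ as $\eta_0\to0$.
\end{proof}

For (R1), we give a quantitative version of the intersecting paths argument of Sep\'ulveda and Ziliotto \cite[Section 4]{SZ}. Write $u_t:=\Psi^tf$. If Player 1 plays optimally for $u_n$ from $z$, then $u_n(z)$ is at most the payoff of the first $k$ stages plus $u_{n-k}$ at the point reached. If Player 2 plays optimally, the reverse inequality holds.

Let $z,z'\in B_{\eta n}$, with $\eta$ small compared with $\eta_0$, and assume the event of Lemma \ref{lem:lln}. We bound $u_n(z)-u_n(z')$ from above. Player 2 can bring the token from $z$ to the row of $z'$. At a cost of $C\eta n$, we may thus assume that $z$ and $z'$ lie on the same row, in $B_{4\eta n}$. Choose coordinates so that $z=(0,0)$ and $z'=(-2a,0)$, with $0\le a\le4\eta n$.

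From $z'$, let Player 1 always move right and let Player 2 play optimally. The token is at $(x,\psi(x))$ after $x+2a$ stages, for some function $\psi$. After a reflection, we may assume that $\psi(0)\ge0$. From $z$, let Player 2 always move up and let Player 1 play optimally. The token is at $(x_k,k)$ after $k$ stages.

The gap $F_k:=\psi(x_k)-k$ starts from an even number in $[0,2a]$, and its increments are $0$ or $-2$. Stop at the first $k$ such that $F_k=0$ or $k=n-2a$. Up to this time,
\[
x_k\le k\le\psi(x_k)\le x_k+2a.
\]
In particular, $x_k$ remains in the domain of $\psi$. These inequalities also show that the play from $z$ up to stage $k$, and the play from $z'$ up to stage $k':=x_k+2a$, each deviate from $(1,1)$ at most $a$ times. Moreover, $k\le k'\le k+2a$.

At the stopping time, either the two endpoints coincide, or they are within distance $2a$ and both remaining horizons are at most $2a$. In both cases, \eqref{eq:time} shows that the continuation values differ by at most $Ca$. By Lemma \ref{lem:lln},
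\[
u_n(z)-u_n(z')\le2\eps n+C\eta n.
\]
This proves (R1).

For (R2), note that $v_n^p$ is within $G$ of $|p_1|-|p_2|$. So it suffices to show that $\oW(p)-\uW(p)\to0$ when both $|p_1|$ and $|p_2|$ tend to infinity. Say that $p_1,p_2\ge G/\eta_0$. Let Player 1 always play $1$. Each deviation of Player 2 from $-1$ increases the terminal payoff by $2p_2$. If she deviates at most $\eta_0n$ times, Lemma \ref{lem:lln} applies. Otherwise, her deviations cost her at least $2Gn$. Hence $\uW(p)\ge p_1-p_2+\mu_{1,-1}-\eps$. In the same way, $\oW(p)\le p_1-p_2+\mu_{1,-1}+\eps$. The other sign patterns are identical, and Theorem \ref{thm:crit} applies.\qed

\subsection{Proof of Theorem \ref{thm:ce}}

Let $(s_z)_{z\in\Z^2}$ be independent uniform signs, and join each $z$ to $z+(s_z,1)$ by an edge. The upward paths are coalescing simple random walks. The points with even coordinate sum therefore form a single tree, almost surely.

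Take $I:=\{-1,1\}^2$, $J:=\{0,1\}$ and $q(i,j):=j\,i$. Thus Player 1 proposes a move, which Player 2 may veto. Call $i$ \emph{legal} at $z$ if $\{z,z+i\}$ is an edge. Set $g(z,i,0):=1$ if $i$ is legal, and $g(z,i,1):=1$ if $i$ is legal and points downward. All other payoffs are $0$. This game has finite range.

Let $D_n(z)$ be the largest number of downward steps in an $n$-step walk from $z$ along the edges. Then $D_{n-1}\le D_n\le D_{n-1}+1$. We check by induction that $nv_n=D_n$. An illegal move yields at most $D_{n-1}(z)$, because it can be vetoed. A veto of a legal move yields $1+D_{n-1}(z)\ge D_n(z)$, so it never helps Player 2. The Shapley equation thus reduces to the recursion that defines $D_n$.

The values of $D_n$ at two adjacent vertices differ by a bounded amount. By ergodicity, $\liminf v_n(0)$ and $\limsup v_n(0)$ are almost surely constant. They belong to $[1/2,1]$, since the token can oscillate along an edge. Fix $\eps>0$. Both probability bounds below follow from Donsker's theorem.

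For even $k$, the upward paths from $(0,-k)$ and from $0$ merge below height $\eps k$ with probability bounded away from $0$. On this event, $D_n(0)\ge k$ for $n=k+2\lceil\eps k\rceil$. This happens for infinitely many $k$ with positive probability. Hence $\limsup v_n(0)\ge1/(1+2\eps)$.

For the other bound we use the classical dual walks (see \cite{TW}). For $x+t$ even, join $(x,t+1)$ to $(x-s_{(x,t)},t)$. These edges form downward coalescing simple random walks that never cross the tree. Start two of them at height $n+1$, near the abscissas $\pm2\sqrt n$. With probability bounded away from $0$, they stay in the strips $\pm[\sqrt n,3\sqrt n]$ down to height $0$, and then merge above height $-\eps n$. On this event, every $n$-step walk from $0$ in the tree stays between them, and so ends above height $-\eps n$. Then $D_n(0)\le(1+\eps)n/2$. Hence $\liminf v_n(0)\le(1+\eps)/2$.

Let $\eps\to0$ and use stationarity.\qed

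\section{Connection with homogenization of Hamilton-Jacobi equations}

\subsection{Stochastic homogenization}

Let $H(p,x,\omega)$ be a random Hamiltonian on $\R^d\times\R^d$ that is stationary in $x$. Assume that it has a finite range of dependence: its restrictions to two sets of positions at distance greater than $\rho$ are independent. Assume also that, uniformly in $\omega$, it is bounded and Lipschitz on $B_R\times\R^d$ for every $R$, and that $H\to+\infty$ as $|p|\to\infty$, uniformly in $(x,\omega)$. Let $u^\eps$ be the viscosity solution of
\[
\partial_tu^\eps+H(\nabla u^\eps,x/\eps,\omega)=0,\qquad u^\eps(0,\cdot)=u_0.
\]

\begin{theorem}\label{thm:HJ}
Let $d\ge2$. There is a deterministic continuous function $\bar H$ such that, almost surely, for every Lipschitz $u_0$, the solution $u^\eps$ converges locally uniformly to the solution of $\partial_tu+\bar H(\nabla u)=0$, $u(0,\cdot)=u_0$.
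\end{theorem}

\begin{proof}
By coercivity, the solutions are Lipschitz, with a constant that depends only on $H$ and on the Lipschitz constant of $u_0$. We may therefore replace $H$ by $H(\Pi p,x,\omega)+|p-\Pi p|$, where $\Pi$ is the projection on a large ball. So we assume that, for some $\beta\geq1$, $H$ is $\beta$-Lipschitz and
\[
|p|/\beta-\beta\le H\le\beta(1+|p|).
\]
For such Hamiltonians, homogenization follows once we know that, for each $p$, the solution with $u_0=\ell_p$ converges almost surely and locally uniformly to $\ell_p-t\bar H(p)$, for some deterministic $\bar H(p)$. This reduction is proved in \cite{DK}; see also \cite[Theorem 3.1]{DSZ}.

Let $S_t$ be the solution semigroup for $\eps=1$. It is monotone, commutes with the addition of constants, and has propagation speed at most $\beta$. Comparison with the equation $\partial_tu+|\nabla u|/\beta=\beta$ gives
\begin{equation}\label{eq:coercive}
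S_tf(x)\le\min_{|y-x|\le t/\beta}f(y)+\beta t.
\end{equation}
Fix $\tau\ge\beta$. Let $\mathcal I$ denote multilinear interpolation from $\Z^d$ to $\R^d$, and let $\Psi f$ be the restriction of $S_\tau\mathcal If$ to $\Z^d$. This is a local operator.

By \eqref{eq:coercive}, $\Psi^{n+1}f(z)\le\Psi^nf(z')+\beta\tau$ for neighbors $z$ and $z'$. With \eqref{eq:time}, this gives (R1). Since $\mathcal I\ell_p=\ell_p$, inequality \eqref{eq:coercive} also gives $\oW(p)\le\tau(\beta-|p|/\beta)$, and hence (R2). By Theorem \ref{thm:crit}, $\uW=\oW=:W_\tau$.

Fix $p$. The functions $S_t\ell_p$ are $M$-Lipschitz, with $M$ independent of $t$ and $\tau$. Each interpolation changes them by at most $M\sqrt d$, so $|\Psi^n\ell_p-S_{n\tau}\ell_p|\le nM\sqrt d$. By a union bound and the Borel-Cantelli lemma, almost surely, for every $R$,
\[
\limsup_{t\to\infty}\ \sup_{|x|\le Rt}\left|\frac{S_t\ell_p(x)-p\cdot x}{t}-\frac{W_\tau(p)}{\tau}\right|\le\frac{M\sqrt d}{\tau}.
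\]
Thus $W_\tau(p)/\tau$ converges as $\tau\to\infty$, to a limit that we call $-\bar H(p)$. The required convergence follows from the identity $u^\eps(t,x)=\eps\,S_{t/\eps}\ell_p(x/\eps)$.
\end{proof}

\subsection{Comparison with literature and perspectives}

Stationarity and ergodicity suffice for homogenization when $H$ is convex \cite{Sou,RT}, and in dimension one \cite{ATY,Gao}. In higher dimension, the counterexamples of \cite{Z,FS} show that the finite range assumption cannot simply be dropped from Theorem \ref{thm:HJ}.

For first-order coercive equations, Theorem \ref{thm:HJ} removes the structural assumptions of \cite{AC,FS}. It gives no rate of convergence, and it does not cover the second-order equations of \cite{AC}. Cardaliaguet and Souganidis \cite{CS} also single out special slopes: they construct correctors at extreme points of convex hulls of sublevel sets of the effective Hamiltonian. Here the special slopes are determined by the upper and lower limits, and no corrector is constructed.

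The following questions remain open.
\begin{enumerate}
\item Does $v_n(z)$ converge almost surely in every i.i.d.\ percolation game? The limit may be random, as the case $q\equiv0$ shows. The payoffs in Theorem \ref{thm:ce} are not i.i.d., so that example does not decide the question. It does show that a proof would have to use more than a finite range of dependence.
\item Which transition functions guarantee (R1) and (R2)? Analogues of the crossing game in higher dimension are natural candidates.
\item Does Theorem \ref{thm:crit} hold for $d=1$? The dimension enters our proof only through the connectedness of $\partial K$.
\item What is the rate of convergence in the benchmark game?
\end{enumerate}

\end{document}
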